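\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\gd}{\mathsf g}
\newcommand{\OO}{\mathcal O}
\newcommand{\Amp}{\mathcal A}
\newcommand{\hx}{\mathfrak h}
\newcommand{\mx}{\mathfrak m}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{Tree amplitudes in GR\\ as Taylor coefficients\\ of the nonlinear scattering map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
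\maketitle

\begin{abstract}
The tree amplitudes of General Relativity are rational functions of null momenta, defined by formal perturbation theory. We prove that they govern the scattering of actual solutions of the Einstein vacuum equations, to all orders. Let $S$ be the map from incoming to outgoing gravitational radiation, for complete vacuum spacetimes near Minkowski spacetime with Schwartz class incoming news. We construct $S$ in harmonic gauge and show that it is differentiable to any given order near zero. For every $n\ge3$, the Schwartz kernel of its $n$-th derivative at zero is the amplitude with $n+1$ legs times the delta function of momentum conservation. This holds at every real point of the set on which N\"utzi and Reiterer define the amplitudes as $L_\infty$ minimal model brackets. That set includes poles, which acquire the retarded prescription. This answers, for gravity, the question that motivated their work.
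\end{abstract}

\tableofcontents

\section{Introduction}

There are two descriptions of colliding gravitational waves. In one, a solution of $\mathrm{Ricci}=0$ carries radiation from past to future null infinity. In the other, one sums Feynman trees and obtains a rational function of momenta. That trees solve the classical equations as formal series has long been known \cite{bb,afs}, and it is the basis of recursive methods for computing amplitudes \cite{bg,rs,gj}.

N\"utzi and Reiterer \cite{nr} constructed the tree amplitudes of Yang-Mills theory (YM) and General Relativity (GR) as minimal model brackets. They asked for a rigorous account of how these amplitudes connect the incoming and outgoing data of actual solutions. We give one for GR. Write $S(f)$ for the outgoing news of the spacetime with incoming news $f$, and a tilde for the Fourier transform along null infinity. The result is the formula
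\begin{equation}\label{eq:main}
\begin{split}
&\big(D^nS(0)(f_1,\ldots,f_n)\big)^{\sim}(k)\\
&\quad=-2\pi i\,\sgn(k^0)\int\delta^{(4)}\Big(k-\sum_j k_j\Big)\,
\Amp_n^{\rm ret}\big(\tilde f_1(k_1),\ldots,\tilde f_n(k_n)\big)\prod_j d\mu(k_j)
\end{split}
\end{equation}
The left hand side is a derivative of a map defined by exact solutions. On the right, $\Amp_n^{\rm ret}$ is the minimal model bracket with retarded poles, and $\mu$ is the invariant measure on the light cone. The proof has two parts.

\begin{description}
\item[\textnormal{\emph{Part I, Sections \ref{sec:app}, \ref{sec:est}, \ref{sec:map}.}}]
We solve the Einstein equations from past null infinity. An explicit superposition of plane waves and pp-waves contains all long range effects of the incoming radiation. The remainder is controlled, together with its derivatives with respect to the data, by one weighted estimate on $\R^4$. The outcome is Theorem \ref{thm:map}.
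\item[\textnormal{\emph{Part II, Sections \ref{sec:mm}, \ref{sec:taylor}.}}]
We express the minimal model brackets in harmonic gauge and compute the derivatives of $S$ on wave packets. This gives \eqref{eq:main}, stated precisely in Theorem \ref{thm:main}, our main result. Corollary \ref{cor:mix} shows that when $n$ generic weak beams collide, the amplitude is the leading term of the radiation at the sum of their momenta.
\end{description}

The closest earlier work is N\"utzi's thesis \cite{thesis}. It constructs formal power series solutions with controlled asymptotics, and studies their relation to amplitudes within formal perturbation theory. Kozameh and Depaola \cite{kd} recover the four and five graviton amplitudes from an order by order matching of past and future null infinity. For semilinear scalar equations, expansions of the true scattering operator are known, see \cite{bz,cg}. The contribution here is the passage to exact solutions of the quasilinear Einstein equations, for any number of legs and across the poles.

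On the analytic side, the stability theorems \cite{ck,lr,hv} and the asymptotics in \cite{lindblad} start from Cauchy data. Scattering problems were solved by Wang \cite{wang} in higher dimensions, by Lindblad and Schlue \cite{ls} for semilinear models, and by Kadar and Kehrberger \cite{kk} for the Einstein equations near spacelike infinity. We need global solutions that depend differentiably on the data, and therefore give a full construction. It borrows the weak null structure and the use of the gauge condition from Lindblad and Rodnianski \cite{lr}, commutation with Lie derivatives from \cite{lt}, and ghost weights from Alinhac \cite{alinhac}. Spacetime norms of a similar kind appear in \cite{hv,kk}. Differentiating in several parameters to isolate an interaction is familiar from inverse problems \cite{klu}.

We do not treat YM, and we do not claim that the Taylor series converges. We also do not identify the kernel on the codimension two subvariety that is excluded in \cite{nr}. It contains the collinear and forward configurations.

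\section{An informal overview}

\noindent{\bf The long range field.} In the usual harmonic coordinates the light cones of a spacetime with mass drift logarithmically away from those of Minkowski spacetime. Here all the mass arrives as radiation. The field of a pencil of radiation with null direction $\ell$ is a pp-wave \cite{bonnor,as}, proportional to $\ell\otimes\ell$ and logarithmic in the transversal distance. We integrate these fields over all directions. The result is of size $r^{-1}\log r$, but the component that moves the light cones decays integrably at both null infinities. So radiation can be read off along straight lines.

\medskip\noindent{\bf One weight.} The remainder is estimated with a weight of the form $\varpi(r-t)\varpi(-r-t)$, with $\varpi$ increasing. It enforces decay in the past and at spacelike infinity, and it tolerates slow growth in the future. Derivatives with respect to the data are treated as additional commuting vector fields.

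\medskip\noindent{\bf Beams.} A wave packet with momenta near $k_j$ decays rapidly away from a narrow cone about the line $\R k_j$. The product of two non-parallel packets is therefore a Schwartz function on $\R^4$. Hence the mixed derivatives of the solution solve flat wave equations with Schwartz sources, and the Fourier transform turns these equations into the recursion for trees. An internal line that goes on-shell is one more beam, created in the collision.

\section{Preliminaries}

\noindent{\bf Null directions.} We write $x=(t,y)\in\R\times\R^3$, $r=|y|$, $\theta=y/r$. Indices and dot products on $\R^4$ refer to $\eta=\mathrm{diag}(-1,1,1,1)$, while $|\cdot|$ and $\langle\cdot,\cdot\rangle$ are Euclidean. Set $Q(k)=-k\cdot k$, so $\Box e^{ik\cdot x}=Q(k)e^{ik\cdot x}$. For $\omega\in S^2$ let $\ell=(1,\omega)$. Let $T_\omega$ be the space of symmetric trace-free spatial tensors orthogonal to $\omega$, and $\Pi_\omega$ the orthogonal projection onto it.

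\medskip\noindent{\bf The Einstein equations.} The unknown is the symmetric tensor $H$ given by
\[
\gd^{\mu\nu}=|\det g|^{1/2}g^{\mu\nu}=\eta^{\mu\nu}+H^{\mu\nu}
\]
Set $W^\nu=(\dv H)^\nu=\p_\mu H^{\mu\nu}$. Harmonic gauge means $W=0$. The Landau-Lifshitz identity \cite[\S96]{ll} for the Einstein tensor reads
\begin{gather}
2|\det g|\,\mathrm{Ein}^{\mu\nu}=E(H)^{\mu\nu}+\gd^{\mu\nu}\p_\alpha W^\alpha-\gd^{\mu\alpha}\p_\alpha W^\nu-\gd^{\nu\alpha}\p_\alpha W^\mu\label{eq:ll}\\
E(H)=\gd^{\alpha\beta}\p_\alpha\p_\beta H-F(H)(\p H,\p H)=:\Box H-\Lambda(H)\notag
\end{gather}
Here $F(H)$ is a symmetric bilinear form built by contraction from $\gd$ and its inverse. Up to terms with a factor $W$, the form $B=F(0)$ is
\begin{align*}
B(\p H,\p H)^{\mu\nu}={}&\p_\alpha H^{\mu\beta}\p_\beta H^{\nu\alpha}+\tfrac12\eta^{\mu\nu}\p_\alpha H^{\beta\gamma}\p_\beta H^\alpha{}_\gamma+\p_\alpha H^{\mu\beta}\p^\alpha H^\nu{}_\beta\\
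&-\p^\mu H_{\beta\gamma}\p^\beta H^{\nu\gamma}-\p^\nu H_{\beta\gamma}\p^\beta H^{\mu\gamma}\\
&+\tfrac18(2\eta^{\mu\alpha}\eta^{\nu\beta}-\eta^{\mu\nu}\eta^{\alpha\beta})(2\p_\alpha H^{\gamma\lambda}\p_\beta H_{\gamma\lambda}-\p_\alpha\tr H\,\p_\beta\tr H)
\end{align*}

\medskip\noindent{\bf News.} The incoming and outgoing news of $H$ are the limits, if they exist,
\begin{equation}\label{eq:news}
f^{\pm}(s,\omega)=-\lim_{t\to\pm\infty}t\,\Pi_\omega(\p_tH)\big(t,(t+s)\omega\big)
\end{equation}
with $f^-$ incoming. In both cases $\omega$ is the direction of propagation. Let $\mathcal N$ be the space of smooth $f(s,\omega)\in T_\omega$ for which all the norms
\[
|f|_M=\textstyle\sum_{a+b\le M}\sup\,(1+|s|)^M|\p_s^a\nabla_\omega^bf|
\]
are finite.

\medskip\noindent{\bf Parameters and vector fields.} In Part I we fix an order $K$, then take $M$ large and $\eps$ small. The data are families
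\begin{equation}\label{eq:family}
f=f_0+\textstyle\sum_{j=1}^K\lambda_jf_j\qquad|f_j|_M\le\eps\qquad|\lambda_j|\le1
\end{equation}
Constants in $\lesssim$ are independent of $\eps$ and $\lambda$. The letter $\Gamma$ stands for the Lie derivative along a generator of the Poincar\'e group, or the componentwise action of $x^\alpha\p_\alpha$, or one of the $\p_{\lambda_j}$. We write $\Gamma^I$ for products, and $|\Gamma^{\le j}\phi|=\sum_{|I|\le j}|\Gamma^I\phi|$. The $\Gamma$ preserve the conditions $\dv\psi=0$ and $\tr\psi=0$. On Lorentz covariant expressions, such as the terms of $E$, they obey the Leibniz rule. For scaling this holds up to a constant multiple of the expression itself.

\medskip\noindent{\bf Good derivatives.} Set $\sigma=1+|t|+r$ and $\tau=1+|r-|t||$. On $\pm t>0$ set
\[
L=(1,\pm\theta)\qquad\pb_\alpha=\p_\alpha+L_\alpha\p_t\qquad\Pi=\Pi_\theta
\]
For a symmetric tensor $\psi$ write $(L\psi)^\nu=L_\mu\psi^{\mu\nu}$, and let $\mathcal D\psi$ be the list of components of $\pb\psi$ and $\dv\psi$. Then
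\begin{align}
\tau|\p\phi|+\sigma|\pb\phi|&\lesssim|\Gamma^{\le1}\phi|\label{eq:good}\\
|L\p\psi|&\lesssim|\mathcal D\psi|\label{eq:Lpsi}\\
|\psi^{\alpha\beta}\p_\alpha\p_\beta\phi|&\lesssim(\tau^{-1}|L\psi|+\sigma^{-1}|\psi|)\,|\p\Gamma^{\le1}\phi|\label{eq:quasi}
\end{align}
The first is standard \cite{lr}. The other two follow by substituting $\p_\alpha=\pb_\alpha-L_\alpha\p_t$, which in particular gives $(L\p_t\psi)^\nu=\pb_\mu\psi^{\mu\nu}-(\dv\psi)^\nu$.

\begin{lemma}[Weak null structure]\label{lem:null}
We have
\[
B(\p\phi,\p\psi)=\tfrac12\langle\Pi\p_t\phi,\Pi\p_t\psi\rangle\,L\otimes L+\mathcal D\phi*\p\psi+\p\phi*\mathcal D\psi
\]
where $*$ denotes bilinear maps that depend smoothly on $\theta$.
\end{lemma}
\begin{proof}
Up to terms of the last two kinds, we may replace $\p\phi,\p\psi$ by $-L\otimes\Phi$, $-L\otimes\Psi$ with $\Phi=\p_t\phi$, $\Psi=\p_t\psi$. We may also assume $L\Phi=L\Psi=0$, since $\Phi\mapsto L\Phi$ has a right inverse smooth in $\theta$. Then only the last line of $B$ survives. It equals $\frac14(2\Phi^{\alpha\beta}\Psi_{\alpha\beta}-\tr\Phi\tr\Psi)L\otimes L$, and the bracket is $2\langle\Pi\Phi,\Pi\Psi\rangle$.
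\end{proof}

\begin{lemma}[The equation for the gauge condition]\label{lem:W}
For every small $H$,
\begin{equation}\label{eq:W}
\gd^{\alpha\beta}\p_\alpha\p_\beta W=A(H)(\p H,\p W)+\dv E(H)+A'(H)(\p H,E(H))
\end{equation}
where $A,A'$ are bilinear forms built by contraction from $\gd$ and its inverse. If $\tr\psi=0$ and $\dv\psi=0$, then for every vector field $V$,
\begin{equation}\label{eq:Anull}
|A(0)(\p\psi,\p V)|\lesssim|\pb\psi||\p V|+|\p\psi||\pb V|
\end{equation}
\end{lemma}
\begin{proof}
Equation \eqref{eq:W} is the contracted Bianchi identity applied to \eqref{eq:ll}. For \eqref{eq:Anull} it suffices to consider a contraction of $L\otimes\Psi\otimes L\otimes\p_tV$ with one free index, where $\tr\Psi=0$ and $L\Psi=0$. It vanishes unless one index of $\Psi$ is free and the other is paired with $\p_tV$. But then the two factors $L$ are paired, which also gives zero.
\end{proof}

\section*{Part I}
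\addcontentsline{toc}{section}{Part I}
This part constructs the solutions and differentiates them with respect to the data. Amplitudes play no role in it.

\section{An approximate solution from plane waves and pp-waves}\label{sec:app}

We write down a tensor with incoming news $f$ that satisfies the gauge condition exactly and the Einstein equations up to a short range error.

\medskip
For a function $\Phi(s,z,\omega)$ define
\begin{equation}\label{eq:bracket}
[\Phi](x)=\int_{S^2}\Phi(s,z,\omega)\,d\omega\qquad s=\ell\cdot x=\omega\cdot y-t\qquad z=y-(\omega\cdot y)\omega
\end{equation}
Fix a smooth radial function $G$ on $\R^2$ that equals $\log|z|$ for $|z|\ge1$. Set $\rho=\Delta G$, so $\int\rho=2\pi$. We regard both as functions of $|z|$.

\begin{definition}[Approximate solution]
Set $H^0=H^1+H^2$, where
\[
H^1=\tfrac1{2\pi}[f]\qquad\qquad H^2=\tfrac1{4\pi}\big[\,|f|^2\,G\;\ell\otimes\ell\,\big]
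\]
\end{definition}

Let $\iota=(1+\max(|t|-r,0))^{-1}$. We write $\phi=\OO(a)$ if $|\Gamma^I\phi|\lesssim a\,\sigma^\kappa\iota^A$ for every $I$, every $A$ and every $\kappa>0$. Each such bound uses finitely many norms of $f$, and we use finitely many such bounds. By \eqref{eq:good}, $\p\OO(a)=\OO(a/\tau)$.

Let $\mathcal R_\pm$ be the set where $\pm t>0$ and $r\ge\max(2,\sigma/4)$. Outside the closures of these sets $\iota\lesssim\sigma^{-1}$. On them, $\theta$ and $t/r$ have bounded $\Gamma$-derivatives, and $\pb$ is $r^{-1}$ times a combination of the vector fields with coefficients smooth in $\theta$ and $t/r$. Hence $\pb\OO(a)=\OO(a/\sigma)$ there.

\begin{prop}[Properties of $H^0$]\label{prop:app}
The tensor $H^0$ is trace-free and divergence-free, and
\begin{gather}
H^0=\eps\OO(\sigma^{-1})\qquad|L\Gamma^IH^0|\lesssim\eps\tau\sigma^{-2+\kappa}\qquad|\Pi\p_t\Gamma^IH^0|\lesssim\eps\sigma^{-1}\label{eq:H0}\\
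-\Pi\p_tH^0=\pm r^{-1}f(\pm r-t,\pm\theta)+\eps\OO(\sigma^{-2})\quad\text{on }\mathcal R_\pm\label{eq:H0news}\\
E(H^0)=\eps^2\OO(\sigma^{-3}\tau^{-1})\label{eq:err}
\end{gather}
For $b\in\R^4$ with $|b|\le1$, set $f_b(s,\omega)=f(s+\ell\cdot b,\omega)$. Then $H^0(\cdot+b)$ differs from the approximate solution for $f_b$ by $\eps^2\OO(\sigma^{-2})$.
\end{prop}
\begin{proof}
We use Lemma \ref{lem:sphere} and its symbol classes $\Sigma^a$, $\Sigma'$. For fixed $\omega$ the integrands are trace-free and divergence-free, and $\Box$ acts on them as the Laplacian in $z$. So $\Box H^0=\frac1{4\pi}[|f|^2\rho\,\ell\otimes\ell]$.

Since $f\in\Sigma^0$ and $|f|^2G\in\Sigma^\kappa$, we get $H^0=\eps\OO(\sigma^{-1})$, and $|\Gamma^IH^1|\lesssim\eps/\sigma$ without loss. By \eqref{eq:good} and \eqref{eq:Lpsi}, $|\p_tL\Gamma^IH^0|\lesssim\eps\sigma^{-2+\kappa}\iota^A$. Integrating from $t=\pm\infty$ at fixed $y$ gives the second bound in \eqref{eq:H0}.

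Next, $\Gamma^IH^2=[\Phi\,\ell\otimes\ell]$ with $\Phi\in\Sigma^\kappa$. The part of $\omega$ orthogonal to $\theta$ is $r^{-1}(z\times\omega)\times\theta$. So $\Pi\Gamma^IH^2$ is a sum of terms $r^{-2}c(\theta)[\Phi']$ with $\Phi'\in\Sigma^{2+\kappa}$. On $\mathcal R_\pm$ it is therefore $\eps^2\OO(\tau\sigma^{-2})$, and its time derivative is $\eps^2\OO(\sigma^{-2})$. This completes \eqref{eq:H0}. Together with \eqref{eq:exp2} it gives \eqref{eq:H0news}.

It suffices to prove \eqref{eq:err} on $\mathcal R_\pm$. The cubic and higher terms satisfy the bound, and so does $H^{0\,\alpha\beta}\p_\alpha\p_\beta H^0$ by \eqref{eq:quasi}, \eqref{eq:H0} and the Leibniz rule. Modulo the allowed error, both $B(\p H^0,\p H^0)$ and $\Box H^0$ are equal to
\[
\tfrac12r^{-2}|f(\pm r-t,\pm\theta)|^2\,L\otimes L
\]
For the former use Lemma \ref{lem:null} and \eqref{eq:H0news}, for the latter \eqref{eq:exp1}.

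Finally, $H^1$ commutes with translations. In $H^2$ a translation also replaces $G(z)$ by $G(z+b_\perp)$, where $b_\perp$ is the spatial part of $b$ orthogonal to $\omega$. The difference is $b_\perp\cdot z/(1+|z|^2)$ plus a symbol of order $-2$. So the resulting integrand is in $\Sigma'$.
\end{proof}

\section{One weighted estimate for all of spacetime}\label{sec:est}

We bound the difference of two tensors by the difference of their images under $E$, in norms that are adapted to both null infinities.

\medskip
Fix $\delta=\frac1{64}$ and let $p\in\{\frac32,\frac74\}$. Set $\varpi(q)=(1+q)^p$ for $q\ge0$ and $\varpi(q)=(1-q)^{-\delta}$ for $q\le0$. The weight $w=\varpi(r-t)\varpi(-r-t)$ is
\begin{equation}\label{eq:table}
\begin{array}{c||c|c|c|c}
&t\le-r&-r\le t\le0&0\le t\le r&r\le t\\\hline
w&\sigma^p\tau^p&\sigma^p\tau^{-\delta}&\sigma^{-\delta}\tau^p&\sigma^{-\delta}\tau^{-\delta}
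\end{array}
\end{equation}
On a region $t\le t_1$, which may be all of $\R^4$, define
\begin{align*}
\|\phi\|^2&=\sup_t\int w\Big(|\p\phi|^2+\frac{|\phi|^2}{\sigma\tau}\Big)dy+\iint w\Big(\frac{|\p\phi|^2}\sigma+\frac{|\pb\phi|^2}\tau+\frac{|\phi|^2}{\sigma\tau^2}\Big)\\
\|\phi\|_*^2&=\iint w\sigma|\phi|^2
\end{align*}
A subscript $K$ means the sum over all $\Gamma^I\phi$ with $|I|\le K$. We use $p=\frac32$ by default, and a prime indicates $p=\frac74$.

Klainerman's inequality \cite[Section 6.5]{hormander} bounds $\sigma\tau^{1/2}|\phi(t,y)|$ by the $L^2$ norm of $\Gamma^{\le2}\phi(t,\cdot)$. The weights $w$ and $w/\sigma\tau$ are comparable to smooth weights $v$ with $|\Gamma^Iv|\lesssim v$. Hence for both values of $p$,
\begin{equation}\label{eq:ks}
|\p\phi|\lesssim\sigma^{-1}\tau^{-1/2}w^{-1/2}\|\phi\|_2\qquad\qquad|\phi|\lesssim\sigma^{-1/2}w^{-1/2}\|\phi\|_2
\end{equation}

\begin{definition}[Admissible tensor]\label{def:adm}
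A symmetric tensor $\psi$ is admissible if
\[
|\Gamma^{\le2}\psi|\lesssim\eps\sigma^{-1+\delta}\tau^{1/2}\qquad|L\psi|\lesssim\eps\tau/\sigma\qquad|\Pi\p_t\psi|+|\dv\psi|\lesssim\eps/\sigma
\]
\end{definition}
By \eqref{eq:good}, an admissible $\psi$ also satisfies $|\p\Gamma^{\le1}\psi|\lesssim\eps\sigma^{-1+\delta}\tau^{-1/2}$ and $|\mathcal D\psi|\lesssim\eps/\sigma$. The $\Gamma^IH^0$ are admissible by \eqref{eq:H0}.

\begin{theorem}[Nonlinear estimate]\label{thm:est}
Let $K\ge0$ and $H=\hat H+u$ on $t\le t_1$, with $\|u\|_K<\infty$. Suppose $\Gamma^I\hat H$ is admissible for $|I|\le K$ and $\Gamma^Iu$ is admissible for $|I|\le K/2$. Suppose also that $t_1\le0$ or $\dv u=0$. Then for small $\eps$, uniformly in $t_1$,
\[
\|u\|_K\lesssim\|E(H)-E(\hat H)\|_{*,K}+\eps\|\dv u\|'_K
\]
\end{theorem}

The proof uses two lemmas and a Hardy inequality in time. If $v>0$ and $\p_tv\le-v/4\tau$, then
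\begin{equation}\label{eq:hardy}
\p_t(v\phi^2)+\tfrac18v\tau^{-1}\phi^2\le8v\tau(\p_t\phi)^2
\end{equation}
Set $\mx=\sigma^{2\delta}\tau^{-1/4}$. Both $v=w/\sigma\tau$ and $v=\mx w/\sigma\tau$ qualify. Indeed, in each column of \eqref{eq:table} the power of $\sigma$ and the power of $\tau$ in $v$ both decrease with $t$, and the exponent of $\tau$ has modulus at least $\frac14$.

\begin{lemma}[Linear estimate]\label{lem:lin}
If $H$ is admissible and $\|\phi\|<\infty$, then
$\|\phi\|\lesssim\|\gd^{\alpha\beta}\p_\alpha\p_\beta\phi\|_*$. The same holds with primes.
\end{lemma}
\begin{proof}
First let $\phi$ have bounded support. Multiply
\begin{align*}
(\gd^{\alpha\beta}\p_\alpha\p_\beta\phi)\,\p_t\phi={}&\p_\alpha(\gd^{\alpha\beta}\p_\beta\phi\,\p_t\phi)-\tfrac12\p_t(\gd^{\alpha\beta}\p_\alpha\phi\,\p_\beta\phi)\\
&-(\dv H)^\beta\p_\beta\phi\,\p_t\phi+\tfrac12\p_tH^{\alpha\beta}\p_\alpha\phi\,\p_\beta\phi
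\end{align*}
by $-w$ and integrate up to time $t$. The boundary term is comparable to $\int w|\p\phi|^2dy$. The bulk term without $H$ is
\[
\tfrac12w\sum_\pm\frac{\varpi'}{\varpi}(\pm r-t)\,|\nabla\phi\pm\theta\,\p_t\phi|^2\;\gtrsim\;w\big(\sigma^{-1}|\p\phi|^2+\tau^{-1}|\pb\phi|^2\big)
\]
because $(\varpi'/\varpi)(q)\ge\delta/(1+|q|)$. We have $|\p w|\lesssim w/\tau$ and $|\pb w|\lesssim w/\sigma$. So the bulk terms with $H$ are bounded by a constant times
\[
w\big(|\mathcal DH|+\tau^{-1}|LH|+\sigma^{-1}|H|\big)|\p\phi|^2+w\big(|\p H|+\tau^{-1}|H|\big)|\pb\phi|^2
\]
and can be absorbed. Cauchy-Schwarz now bounds the terms of $\|\phi\|$ with derivatives. The other two follow from \eqref{eq:hardy} with $v=w/\sigma\tau$.

In general, apply this to $\chi_T\phi$, where $\chi_T(x)=\chi(x/T)$ and $\chi\in C_c^\infty(\R^4)$ equals one near zero. The commutator is supported in $\sigma\gtrsim T$ and is $\lesssim\sigma^{-1}|\p\phi|+\sigma^{-2}|\phi|$. It tends to zero in $\|\cdot\|_*$ as $T\to\infty$.
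\end{proof}

\begin{lemma}[Good components]\label{lem:goodcomp}
If $\|\psi\|<\infty$, and $t_1\le0$ or $\dv\psi=0$, then
\[
\iint\mx w\sigma^{-1}\big(|\mathcal D\psi|^2+\tau^{-2}|L\psi|^2\big)\lesssim\big(\|\psi\|+\|\dv\psi\|'\big)^2
\]
\end{lemma}
\begin{proof}
For $\pb\psi$ use $\mx/\sigma\le1/\tau$. For $\dv\psi$ use $\mx\le1+\mx^8=1+\sigma^{1/4}\tau^{-2}$, together with $\sigma^{1/4}w\le w'$ on $t\le0$. For $L\psi$ integrate \eqref{eq:hardy} with $v=\mx w/\sigma\tau$, separately over $t<0$ and $t>0$, and use \eqref{eq:Lpsi}. The boundary term at $t=0$ is $\lesssim\|\psi\|^2$, since $\mx\le1$ there. There is no boundary term at $t=-\infty$, because $\|\psi\|<\infty$ forces $\liminf_{t\to-\infty}v|\psi|^2=0$ for almost every $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:est}]
Let $|I|\le K$. By the Leibniz rule, $\gd^{\alpha\beta}\p_\alpha\p_\beta\Gamma^Iu$ is a combination of the $\Gamma^J(E(H)-E(\hat H))$ with $|J|\le K$, and of terms of three kinds:
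\begin{equation}\label{eq:kinds}
\psi^{\alpha\beta}\p_\alpha\p_\beta\phi\qquad\quad B(\p\phi,\p\psi)\qquad\quad O\big(|\psi_1|\cdots|\psi_j|\,|\p\phi||\p\psi|\big),\ \ j\ge1
\end{equation}
Each factor is some $\Gamma^J\hat H$ or $\Gamma^Ju$, the orders add up to at most $K$, and at least one factor comes from $u$. In the first kind, $\phi=\Gamma^Ju$ occurs only with $|J|<K$. Let $v$ be a factor of highest order among those from $u$. All other factors are admissible. We get these bounds:
\begin{itemize}
\item First kind with $\phi=v$, by \eqref{eq:quasi}: $\eps\sigma^{-1}|\p\Gamma^{\le1}v|$.
\item First kind with $\psi=v$, by \eqref{eq:quasi}: $\eps\sigma^{-1}\tau^{-1}(\mx^{1/2}|Lv|+|v|)$.
\item Second kind, by Lemma \ref{lem:null}: $\eps\sigma^{-1}(|\p v|+\mx^{1/2}|\mathcal Dv|)$.
\item Third kind: $\eps\sigma^{-1}(|\p v|+\tau^{-1}|v|)$.
\end{itemize}
By Lemma \ref{lem:goodcomp}, each has $\|\cdot\|_*\lesssim\eps(\|u\|_K+\|\dv u\|'_K)$. Apply Lemma \ref{lem:lin}, sum over $I$, and absorb $\eps\|u\|_K$.
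\end{proof}

\section{The scattering map is differentiable}\label{sec:map}

We correct $H^0$ to an exact solution and extract its outgoing news.

\begin{theorem}[The scattering map and its derivatives]\label{thm:map}
There is an $\eps_*>0$, and for every $m\ge2$ a ball $U_m=\{|f|_M<\eps\}\subseteq\mathcal N$, such that:
\begin{itemize}
\item \emph{Solution:} For $f\in U_m$ there is a unique $H$ on $\R^4$ with $E(H)=0$, $\dv H=0$ and $\|H-H^0\|_4\le\eps_*$. Its metric is $C^m$, Ricci-flat, globally hyperbolic and causally geodesically complete.
\item \emph{News:} The limits \eqref{eq:news} exist locally uniformly, and $f^-=f$. Set $S(f)=f^+$.
\item \emph{Differentiability:} The map $S$ is $C^m$ from $(U_m,|\cdot|_M)$ to the bounded continuous functions on $\R\times S^2$. Along families \eqref{eq:family} and for $|\alpha|\le m$, the derivative $\p_\lambda^\alpha H$ is $C^2$, satisfies $\|\p_\lambda^\alpha(H-H^0)\|<\infty$, and has outgoing news $\p_\lambda^\alpha S(f)$.
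\item \emph{Translations:} If $|b|\le1$ and $f,f_b\in U_m$, then $S(f_b)=S(f)_b$.
\end{itemize}
\end{theorem}

We first recover admissibility from the norm, and then estimate the gauge condition.

\begin{lemma}[Pointwise bounds]\label{lem:point}
Let $H=H^0+u$ with $\|u\|_K\le\eps$ on $t\le t_1$. If $t_1>0$, assume $E(H)=0$ and $\dv H=0$. Then $\Gamma^Iu$ is admissible for $|I|\le K-4$. If $t_1=\infty$, then for these $I$ the outgoing news of $\Gamma^IH$ exists and is $O(\eps)$. The convergence is uniform in $\lambda$ and locally uniform in $(s,\omega)$.
\end{lemma}
\begin{proof}
On $t\le0$ we have $w\ge\sigma$. So \eqref{eq:ks} gives $|\Gamma^{\le K-2}u|\lesssim\eps/\sigma$, which suffices.

Let $t\ge0$ and $|J|\le K-2$. By \eqref{eq:ks}, $|\p\Gamma^Ju|$ is $\lesssim\eps\sigma^{-1+\delta}\tau^{-5/4}$ for $r\ge t$ and $\lesssim\eps\sigma^{-1+\delta}\tau^{-1/2}$ for $r\le t$. Also $\Gamma^Ju\to0$ as $r\to\infty$. Integrating in $r$ from infinity,
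\[
|\Gamma^Ju|\lesssim\eps\sigma^{-1+\delta}\tau^{-1/4}\quad(r\ge t)\qquad\qquad|\Gamma^Ju|\lesssim\eps\sigma^{-1+\delta}\tau^{1/2}\quad(r\le t)
\]
For $|J|\le K-3$, the gauge condition and \eqref{eq:good}, \eqref{eq:Lpsi} give $|\p_rL\Gamma^Ju|\lesssim\sigma^{-1}|\Gamma^{\le K-2}u|$. A second integration from infinity yields
\begin{equation}\label{eq:Lu}
|L\Gamma^Ju|\lesssim\eps\tau\sigma^{-5/4+\delta}
\end{equation}

It remains to bound $\Pi\p_t\psi$ for $\psi=\Gamma^IH$, $|I|\le K-4$. The tensor $\Box\psi$ is a sum of terms \eqref{eq:kinds} with factors $\Gamma^JH$, $|J|\le K-4$. Since $\Pi(L\otimes L)=0$, the bounds above with \eqref{eq:H0}, \eqref{eq:quasi} and Lemma \ref{lem:null} give $|\Pi\Box\psi|\lesssim\eps\sigma^{-9/4+2\delta}$. The projection $\Pi$ commutes with $\p_t$ and $\p_r$. Hence on $r\ge(1+t)/2$,
\[
\big|(\p_t+\p_r)(\p_t-\p_r)(r\Pi\psi)\big|=\big|r^{-1}\Pi\Delta_{S^2}\psi-r\Pi\Box\psi\big|\lesssim\eps\sigma^{-5/4+2\delta}
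\]
This is integrable along outgoing rays. Such a ray enters the region at $t=0$ or at $r=(1+t)/2$, where $\tau\approx\sigma$ and $|\p(r\psi)|\lesssim\eps$. So $(\p_t-\p_r)(r\Pi\psi)$ is $O(\eps)$ and converges along the rays, with the stated uniformity. Moreover
\[
|(\p_t+\p_r)(r\Pi\psi)|\lesssim|\Gamma^{\le1}\psi|\lesssim\eps\sigma^{-1+\delta}\tau^{1/2}
\]
which is $O(\eps)$ and tends to zero along the rays. Adding the two gives the claims about $r\Pi\p_t\psi$. On $r\le(1+t)/2$ we have $\tau\approx\sigma$, and $|\p\psi|\lesssim\eps/\sigma$ is already known.
\end{proof}

\begin{lemma}[The gauge error of a truncated problem]\label{lem:gauge}
Let $K\ge8$, $t_1\le0$ and $T\ge1$. Let $u$ be smooth with bounded support in $t\le t_1$, with $\|u\|_K\le\eps$ and
\begin{equation}\label{eq:trunc}
E(H^0+u)=(1-\chi_T)E(H^0)
\end{equation}
Then $W=\dv u$ satisfies $\|W\|'_K\lesssim\eps^2T^{-1/10}$.
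\end{lemma}
\begin{proof}
Apply $\Gamma^I$ with $|I|\le K$ to \eqref{eq:W}. We estimate $\gd^{\alpha\beta}\p_\alpha\p_\beta\Gamma^IW$ in $\|\cdot\|'_*$. Call a factor $\Gamma^Ju$ high if $|J|>K/2$. A term has at most one high factor. All other factors from $H$ are admissible.

Consider a term with a factor $V=\Gamma^JW$ and no high factor. We claim that it is bounded by
\[
\eps\sigma^{-1}|\p\Gamma^{\le K}W|+\eps(\sigma\tau)^{-1/2}|\pb\Gamma^{\le K}W|
\]
For commutator terms this is \eqref{eq:quasi}. For $A(0)(\p\Gamma^{J'}H^0,\p V)$ it is \eqref{eq:Anull}. For $A(0)(\p\Gamma^{J'}u,\p V)$ it follows from $|\p\Gamma^{J'}u|\lesssim\eps/\sigma$. For cubic and higher terms it follows from admissibility. These terms have norm $\lesssim\eps\|W\|_K'$.

If there is a high factor $v$, then $V$ has order below $K/2$, and the term is $\lesssim(|\p v|+\tau^{-1}|v|)\,|\p\Gamma^{\le1}V|$. By \eqref{eq:ks}, $|\p\Gamma^{\le1}V|\lesssim\sigma^{-1}(w')^{-1/2}\|W\|'_K$. Since $w\ge1$ on $t\le0$, the norm is again $\lesssim\eps\|W\|_K'$.

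The terms containing $E(H)$ are supported in $\sigma\gtrsim T$. By \eqref{eq:err} they are
\[
\lesssim\eps^2\sigma^{-3+\kappa}\tau^{-1}\iota^A\big(1+|\p\Gamma^{\le K}u|+\tau^{-1}|\Gamma^{\le K}u|\big)
\]
The squared norm of the first summand is $\lesssim\eps^4\int_T^\infty\sigma^{7/4-3+2\kappa}d\sigma\lesssim\eps^4T^{-1/5}$. The other two have norm $\lesssim\eps^2T^{-1}\|u\|_K$. Lemma \ref{lem:lin} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:map}]
We use the local theory of quasilinear wave systems \cite[Section 6.4]{hormander}. Solutions are locally unique, have finite speed of propagation, and keep their Sobolev regularity in $x$ and in parameters. They continue as long as $H$ is small and bounded in $C^2$.

\emph{The past.} Let $K\ge8$. Solve \eqref{eq:trunc} with $u=0$ for $t\ll-T$. The source $\chi_TE(H^0)$ is smooth with compact support, so $u$ is smooth with bounded support up to any time of existence. By \eqref{eq:err} and \eqref{eq:table},
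\[
\|E(H^0)\|_{*,K}^2+\|\chi_TE(H^0)\|_{*,K}^2\lesssim\eps^4\int_1^\infty\!\!\int_1^\infty\sigma^{-3/2+2\kappa}\tau^{-2}\,d\sigma\,d\tau\lesssim\eps^4
\]
on all of $\R^4$. As long as $\|u\|_K\le\eps$ on $t\le t_1\le0$, Theorem \ref{thm:est} with Lemmas \ref{lem:point} and \ref{lem:gauge} gives $\|u\|_K\lesssim\eps^2$. By continuity in $t_1$, the solution exists with this bound up to $t=0$.

By \eqref{eq:ks} and Arzel\`a-Ascoli, a subsequence converges as $T\to\infty$, locally in $C^{K-3}$ with respect to $(x,\lambda)$. The limit satisfies $E(H)=0$ and $\|u\|_K\lesssim\eps^2$. It satisfies $\dv H=0$ by Lemma \ref{lem:gauge}.

\emph{The future.} Now let $K=m+6$, and carry out the previous step at order $K+6$. Continue the solution of $E(H)=0$ to $t>0$. It is $C^{K+2}$ in $(x,\lambda)$. By \eqref{eq:W}, $\dv H$ remains zero. On bounded time intervals $\sigma\approx\tau\approx1+r$, so $\|u\|_K$ is an ordinary weighted Sobolev norm. By the usual energy inequality it is finite and continuous in $t_1$ while the solution exists. As long as $\|u\|_K\le\eps$, Theorem \ref{thm:est} and Lemma \ref{lem:point} give $\|u\|_K\lesssim\eps^2$. So the solution is global and obeys this bound. It is Ricci-flat by \eqref{eq:ll}. The slices of constant $t$ are Cauchy surfaces since $H$ is uniformly small. Completeness is Lemma \ref{lem:complete}.

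\emph{Uniqueness.} By Lemma \ref{lem:point}, two solutions in the stated class are admissible on $t\le0$, with $\eps_*$ in place of $\eps$. They agree there by Theorem \ref{thm:est} with $K=0$, and then everywhere by local uniqueness.

\emph{News and differentiability.} By \eqref{eq:ks}, $t\,\p u\to0$ as $t\to-\infty$. So $f^-=f$ by \eqref{eq:H0news}. By Lemma \ref{lem:point}, $f^+$ exists, and up to $m+2$ derivatives in $\lambda$ can be taken under the limit and are $O(\eps)$. This is uniform over all families \eqref{eq:family}. Hence the directional derivatives of $S$ up to order $m+2$ are multilinear maps bounded uniformly on $U_m$. Taylor's formula shows that $S$ is $C^m$.

\emph{Translations.} We have $\|u(\cdot+b)\|_4\lesssim\|u\|_5$, and a term $\eps^2\OO(\sigma^{-2})$ has norm $\lesssim\eps^2$. By Proposition \ref{prop:app} and uniqueness, $H(\cdot+b)$ is the solution for $f_b$. Its outgoing news is $S(f)_b$, because the limit \eqref{eq:news} is locally uniform.
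\end{proof}

\begin{remark}[The news is measured by curvature]
Along the lines in \eqref{eq:news} we have $|LH|\lesssim|t|^{-5/4+\delta}$, by \eqref{eq:H0}, \eqref{eq:ks} and \eqref{eq:Lu}. So the lines are null up to an integrable error. By \eqref{eq:good}, the projection $\Pi$ of the tidal tensor $R_{0i0j}$ is $\frac12\Pi\p_t^2H+O(|t|^{-2+2\delta})$ there. Hence $2t$ times this projection tends to $\p_sf^\pm$.
\end{remark}

\section*{Part II}
\addcontentsline{toc}{section}{Part II}
This part computes the derivatives $D^nS(0)$. By Theorem \ref{thm:map} they are continuous multilinear maps on $\mathcal N$, for every $n$. We extend them complex multilinearly.

\section{The minimal model brackets in harmonic gauge}\label{sec:mm}

The amplitudes of \cite{nr} are defined using frames and connections. We show that the harmonic gauge recursion for the metric computes the same objects. The idea is that both give the coefficient of one secular term.

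\medskip
Let $C=\{\nu\ell(\omega):\nu\in\R\setminus0,\ \omega\in S^2\}$ be the real light cone, with both halves and without the origin. For $k=\nu\ell(\omega)$ write $T_k=T_\omega\otimes\C$ and $\Pi_k=\Pi_\omega$. Let $k_1,\ldots,k_n\in C$ have sum $k\in C$. For $J\subseteq[n]=\{1,\ldots,n\}$ set $k_J=\sum_{j\in J}k_j$ and $Q_J=Q(k_J)$. Call $J$ internal if $1<|J|<n$. In this section $Q_J\ne0$ for all internal $J$.

We use the following facts about the differential graded Lie algebra of GR, from \cite{rt} and \cite[Part I]{nr}.
\begin{itemize}
\item Its differential $d$ and bracket are constant coefficient differential operators. An element $U$ of degree one determines a frame, hence a metric, which is $\eta$ for $U=0$. Elements of degree zero generate diffeomorphisms and frame rotations.
\item If $dU+\frac12[U,U]=0$, then the metric is Ricci-flat.\footnote{The equation says that the connection is torsion-free and that its curvature is a Weyl tensor. The implication is algebraic, so it also holds for complex $U$ with nilpotent parameters.}
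\item On plane waves of momentum $k$, the differential $d_k$ is exact if $Q(k)\ne0$. For $k\in C$ its homology is $\hx^1_k\oplus\hx^2_k$, with both summands of dimension two. A class in $\hx_k^1$ is determined by its linearized Weyl tensor.
\item With a dot denoting $\p/\p k^0$, the map $\dot d_k/\dot Q$ induces an isomorphism $\hx^1_k\to\hx^2_k$. Its inverse is denoted $h_Q$.
\end{itemize}
A linearized vacuum solution $he^{ik\cdot x}$ with $k\in C$ is the sum of $\Pi_khe^{ik\cdot x}$ and a pure gauge plane wave, and $\Pi_k$ annihilates pure gauge waves. So applying $\Pi_k$ to the linearization of $H$ defines an injective map $\hx^1_k\to T_k$. It is an isomorphism by dimension, and we identify the two spaces.

Given $e_j\in T_{k_j}$, choose representing cocycles $U_{\{j\}}$ and define recursively
\[
R_J=\tfrac12\sum_{J'\sqcup J''=J}[U_{J'},U_{J''}]\qquad\qquad d_{k_J}U_J=-R_J\quad(J\text{ internal})
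\]
with $J',J''$ nonempty. Each $R_J$ is a cocycle by the Jacobi identity. Solving for $U_J$ with a homotopy and expanding gives the sum over trivalent trees. Thus the class of $R_{[n]}$ is the minimal model bracket $\{e_1,\ldots,e_n\}$, up to a sign that depends only on $n$.

\begin{definition}[Amplitude]
Set
\[
\Amp_n(e_1,\ldots,e_n)=-h_Q(\text{class of }R_{[n]})=\pm h_Q\{e_1,\ldots,e_n\}\in T_k
\]
\end{definition}

The harmonic gauge recursion is of the kind used in \cite{bg,rs,gj}. Work over $\C[\lambda_1,\ldots,\lambda_n]/(\lambda_1^2,\ldots,\lambda_n^2)$ and write $\lambda^J=\prod_{j\in J}\lambda_j$. Define $a_J$ and $h_J$ by
\begin{equation}\label{eq:rec}
\Lambda\Big(\sum_J\lambda^Jh_Je^{ik_J\cdot x}\Big)=\sum_J\lambda^Ja_Je^{ik_J\cdot x}\qquad h_{\{j\}}=e_j\qquad h_J=\frac{a_J}{Q_J}
\end{equation}
with the last equation for internal $J$. This is a recursion because $\Lambda$ has no linear term, so that $a_J$ only involves the $h_{J'}$ with $J'\subsetneq J$.

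\begin{prop}[The two recursions agree]\label{prop:agree}
We have $\Amp_n(e_1,\ldots,e_n)=\Pi_ka_{[n]}$.
\end{prop}
\begin{proof}
Since $te^{ik\cdot x}=i\,\p_{k^0}e^{ik\cdot x}$, we have
\[
d\big((t\alpha+\beta)e^{ik\cdot x}\big)=(t\,d_k\alpha+i\dot d_k\alpha+d_k\beta)\,e^{ik\cdot x}
\]
Let $\alpha$ be a cocycle of class $\Amp_n/(2ik^0)$. As $\dot Q=2k^0$, the cocycle $i\dot d_k\alpha+R_{[n]}$ is exact, say equal to $-d_k\beta$. Then
\[
U=\sum_{\emptyset\ne J\subsetneq[n]}\lambda^JU_Je^{ik_J\cdot x}+\lambda^{[n]}(t\alpha+\beta)e^{ik\cdot x}
\]
solves $dU+\frac12[U,U]=0$. Its Ricci-flat metric has the form
\[
H=\sum_{\emptyset\ne J\subsetneq[n]}\lambda^Jh'_Je^{ik_J\cdot x}+\lambda^{[n]}(t\alpha'+\beta')e^{ik\cdot x}\qquad\quad2ik^0\,\Pi_k\alpha'=\Amp_n
\]
Apply the formal diffeomorphisms generated by vector fields $\lambda^J\xi_Je^{ik_J\cdot x}$, $J\ne[n]$, in order of increasing $|J|$. They preserve the form of $H$ and do not change $\alpha'$. For $|J|=1$ we arrange $h'_{\{j\}}=e_j$. For internal $J$, the divergence of the $\lambda^J$ term changes by $\pm Q_J\xi_Je^{ik_J\cdot x}$, so we can make it zero. Then \eqref{eq:ll} gives $h'_J=h_J$ by induction.

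The coefficient of $\lambda^{[n]}$ in \eqref{eq:ll} now reads
\[
(2ik^0\alpha'-a_{[n]})^{\mu\nu}e^{ik\cdot x}+\eta^{\mu\nu}\p_\gamma W^\gamma-\p^\mu W^\nu-\p^\nu W^\mu=0
\]
where $W$ depends only on $t$ and $k\cdot x$. The projection $\Pi_k$ annihilates the terms with $W$.
\end{proof}

\section{Amplitudes are the Taylor coefficients}\label{sec:taylor}

We now join Theorem \ref{thm:map} and Proposition \ref{prop:agree}.

\medskip
On $C$ use the measure $d\mu=\delta^{(1)}(Q)\,d^4k=\frac12|\nu|\,d\nu\,d\omega$. For a bounded news $f$ define a distribution on $C$ by
\[
\tilde f(\nu\ell(\omega))=\frac1{2\pi^2|\nu|}\int f(s,\omega)e^{-i\nu s}ds
\]
A \emph{packet} is an $f\in\mathcal N\otimes\C$ with $\tilde f\in C_c^\infty(C)$. The normalization is such that
\begin{equation}\label{eq:packet}
f(s,\omega)=\pi\int\tilde f(\nu\ell)e^{i\nu s}|\nu|\,d\nu\qquad\qquad H^1=\int_C\tilde f(k)e^{ik\cdot x}d\mu(k)
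\end{equation}
Restricted to packets, $D^nS(0)$ has a Schwartz kernel $\mathcal K_n(k;k_1,\ldots,k_n)$ relative to $\mu$. It is a distribution on $C^{n+1}$.

\begin{definition}[Regular configuration]
A point of $C^{n+1}$ is regular if $k=k_1+\cdots+k_n$, no two of $k,k_1,\ldots,k_n$ are parallel, and $Q_J=0$ for at most one internal $J$.
\end{definition}
In \cite[Part II]{nr} the amplitudes with $N=n+1\ge4$ legs are defined on $X_N-Z_N$. Here $X_N$ is the irreducible variety of $N$ complex null momenta with sum zero, and $Z_N$ is the union of the pairwise intersections of the polar divisors. Outside $Z_N$ no two momenta are parallel, and for $N\ge5$ each polar divisor belongs to only one $Q_J$. Real null vectors with a null sum are parallel. Hence every real point of $X_N-Z_N$ is regular, with $k_N=-k$.

Suppose $Q_{J_0}=0$ at a regular point. Then $|J_0|\le n-2$, since otherwise $k$ would be parallel to some $k_j$. Also
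\begin{equation}\label{eq:notpar}
k_{J_0}\notin\R k_j\quad\text{for all }j\notin J_0
\end{equation}
since otherwise $Q_{J_0\cup\{j\}}$ would vanish too. The sum of two non-parallel momenta is a submersion $C^2\to\R^4$. Applying this to $J_0$ and its complement shows that $(k_{[n]},Q_{J_0})$ is a submersion $C^n\to\R^5$ near the point. By \eqref{eq:rec} and Proposition \ref{prop:agree}, $Q_{J_0}\Amp_n$ is smooth there. So the following distribution is well defined on the set $k=k_{[n]}$:
\[
\Amp_n^{\rm ret}=\frac{Q_{J_0}\Amp_n}{Q_{J_0}+i0\,k_{J_0}^0}
\]
If no internal $Q_J$ vanishes, then $k_{[n]}$ is a submersion and we set $\Amp_n^{\rm ret}=\Amp_n$.

\begin{theorem}[Amplitudes from actual solutions]\label{thm:main}
We have $S(0)=0$ and $DS(0)f=f$. Every $\mathcal K_n$ is supported on $k=k_1+\cdots+k_n$. For $n\ge3$, near every regular configuration,
\[
\mathcal K_n=-2\pi i\,\sgn(k^0)\;\delta^{(4)}(k-k_1-\cdots-k_n)\;\Amp_n^{\rm ret}
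\]
For packets $f_j$ supported close enough to the momenta $k_j$ of such a configuration, \eqref{eq:main} holds as an identity of smooth functions on $C$.
\end{theorem}

We need two facts about the flat wave equation. For a function on $\R^4$ write $\phi=\int\hat\phi(k)e^{ik\cdot x}d^4k$.

\begin{lemma}[Beams]\label{lem:beam}
Let $\hat\phi$ be $\delta^{(1)}(Q)$ or $(Q+i0k^0)^{-1}$, multiplied by some $c\in C_c^\infty(\R^4\setminus0)$. Then $\phi$ and its derivatives are polynomially bounded. They decay rapidly in every closed cone that meets $\R\cdot\mathrm{supp}\,c$ only in the origin.
\end{lemma}
\begin{proof}
The first claim holds since $\hat\phi$ has compact support. The fields $k_\mu\p/\p k^\nu-k_\nu\p/\p k^\mu$ are divergence-free and annihilate both distributions. They map the phase $k\cdot x$ to $k_\mu x_\nu-k_\nu x_\mu$, and $|k\wedge x|\gtrsim|x|$ for $k\in\mathrm{supp}\,c$ and $x$ in the cone. Integrate by parts repeatedly.
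\end{proof}

\begin{lemma}[Radiation from a Schwartz source]\label{lem:rad}
Let $\Box\phi=\psi$ with $\psi$ Schwartz and $\|\phi\|<\infty$. Then $\phi$ is the retarded solution, so that $\hat\phi=\hat\psi/(Q+i0k^0)$ away from $k=0$. Its outgoing news satisfies
\[
\tilde f^+(k)=-2\pi i\,\sgn(k^0)\,\Pi_k\hat\psi(k)
\]
\end{lemma}
\begin{proof}
Use Lemma \ref{lem:lin} with $H=0$. Approximating $\psi$ by compactly supported sources shows that the retarded solution has finite norm. By the same lemma it is equal to $\phi$. Kirchhoff's formula gives, as $t\to\infty$,
\[
t\,\phi(t,(t+s)\omega)\to-\frac1{4\pi}\int\psi(\omega\cdot y'-s,y')\,dy'=-2\pi^2\int\hat\psi(\nu\ell)e^{i\nu s}d\nu
\]
Replacing $\phi$ by $-\p_t\phi$ inserts a factor $i\nu$. Compare with \eqref{eq:packet}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $f=0$ the solution is $H=0$. For $f=\sum_j\lambda_jf_j$, let $H_J$ and $\Lambda_J$ be the derivatives $\prod_{j\in J}\p_{\lambda_j}$ of $H$ and $\Lambda(H)$ at $\lambda=0$. They are multilinear in the $f_j$, which we may therefore take to be complex. We have $\Box H_J=\Lambda_J$. Here $\Lambda_J$ is a sum of products of derivatives of $H_{J_1},\ldots,H_{J_q}$, over partitions of $J$ into $q\ge2$ parts.

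For $J=\{j\}$, the difference of $H_J$ and $\frac1{2\pi}[f_j]$ is a free wave of finite norm. It vanishes by Lemma \ref{lem:lin}. By \eqref{eq:exp2}, $DS(0)f_j=f_j$.

The translation $f\mapsto f_b$ multiplies $\tilde f$ by $e^{ik\cdot b}$. So $e^{ik\cdot b}\mathcal K_n=e^{ik_{[n]}\cdot b}\mathcal K_n$ for $|b|\le1$, which proves the claim about the support.

Now fix a regular configuration, and let $f_j$ be packets supported close to the $k_j$. Their supports in $\omega$ are disjoint, so $\langle f_i,f_j\rangle=0$ for $i\ne j$. Hence $H^0$ does not contribute to $H_J$ for $|J|\ge2$, and $\|H_J\|<\infty$ by Theorem \ref{thm:map}. We show by induction on $|J|\ge2$ that
\begin{equation}\label{eq:ind}
\Lambda_J\text{ is Schwartz}\qquad\mathrm{supp}\,\hat\Lambda_J\text{ is close to }k_J\qquad\hat H_J=\frac{\hat\Lambda_J}{Q+i0k^0}
\end{equation}
No $k_J$ is zero, by regularity and \eqref{eq:notpar}. Consider a product in $\Lambda_J$. By induction, a factor $H_{J'}$ with $|J'|\ge2$ and $J'\ne J_0$ is Schwartz, since its Fourier support misses the light cone. The other possible factors are the $H_{\{j\}}$ and $H_{J_0}$. By Lemma \ref{lem:beam} they are polynomially bounded, and they decay rapidly outside narrow cones about $\R k_j$ and $\R k_{J_0}$ respectively. Two such factors in one product have disjoint index sets. So their lines are different, by regularity and \eqref{eq:notpar}. Thus every product is Schwartz. Fourier supports add under products, and Lemma \ref{lem:rad} completes the induction.

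Replace $(Q+i0k^0)^{-1}$ by $(Q+i\zeta k^0)^{-1}$, $\zeta>0$, in the step $J=J_0$ of the recursion \eqref{eq:ind}. Call the final source $\Lambda^\zeta_{[n]}$. Convolution is continuous on distributions supported in a fixed compact set. So $\hat\Lambda^\zeta_{[n]}\to\hat\Lambda_{[n]}$ as distributions when $\zeta\to0$. For $\zeta>0$ all integrals converge absolutely, and \eqref{eq:packet} gives
\[
\hat\Lambda^\zeta_{[n]}(k)=\int\delta^{(4)}(k-k_{[n]})\;a^\zeta_{[n]}\big(\tilde f_1(k_1),\ldots,\tilde f_n(k_n)\big)\prod_jd\mu(k_j)
\]
for $k\in\R^4$. Here $a^\zeta_{[n]}$ is given by \eqref{eq:rec} with the same replacement. That recursion makes sense whether or not $k_{[n]}$ is null.

The factor $h_{J_0}$ occurs at most once in each term. So $a^\zeta_{[n]}=a'+a''/(Q_{J_0}+i\zeta k_{J_0}^0)$ with $a',a''$ smooth and independent of $\zeta$. Use $k_{[n]}$ and $Q_{J_0}$ as five of the coordinates on $C^n$. The integral then converges as $\zeta\to0$, uniformly in $k$, to the smooth function given by the same formula with $i0$ in place of $i\zeta$. If there is no $J_0$, this limit is not needed.

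For $k\in C$, Proposition \ref{prop:agree} gives $Q_{J_0}\Amp_n=\Pi_k(Q_{J_0}a'+a'')$. Therefore
\[
\Pi_k\Big(a'+\frac{a''}{Q_{J_0}+i0k_{J_0}^0}\Big)=\Amp_n^{\rm ret}
\]
By Theorem \ref{thm:map}, $D^nS(0)(f_1,\ldots,f_n)$ is the outgoing news of $H_{[n]}$. Lemma \ref{lem:rad} now gives \eqref{eq:main}. The formula for $\mathcal K_n$ follows, since tensor products span a dense space of test functions.
\end{proof}

\begin{corollary}[Colliding beams]\label{cor:mix}
Take a regular configuration with $n\ge3$ and with $k_1,\ldots,k_n$ linearly independent over $\mathbb Q$. Let $f_j$ be packets supported close enough to the $k_j$, and set $f=\sum_j(f_j+\bar f_j)$. Let $\mathcal I$ be the right hand side of \eqref{eq:main}. Then, as distributions on a neighborhood of $k$ in $C$,
\[
S(\eps f)^\sim=\eps^n\,\mathcal I+O(\eps^{n+1})\qquad(\eps\to0)
\]
\end{corollary}
\begin{proof}
Apply Taylor's theorem to the $C^{n+1}$ map $S$. The packet $\bar f_j$ is supported near $-k_j$. So each term of order at most $n$ is supported near some $\sum_jc_jk_j$, with integers $c_j$ and $\sum_j|c_j|$ at most the order. This point equals $k$ only if all $c_j=1$. The corresponding terms are the $n!$ permutations of $\frac{\eps^n}{n!}D^nS(0)(f_1,\ldots,f_n)$.
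\end{proof}

\begin{remark}[The converse direction]
Regular configurations are smooth real points of the irreducible variety $X_N$, and they form a nonempty open set of real points. They are therefore Zariski dense. So the map $S$, which involves only real spacetimes, determines every amplitude with at least four legs at all complex momenta.
\end{remark}

\appendix

\section{On integrals over the sphere of directions}

Let $\Sigma^a$ be the space of smooth $\Phi(s,z,\omega)$ on $\R\times\R^3\times S^2$ with
\[
|\p_s^i\p_z^\beta\nabla_\omega^j\Phi|\lesssim(1+|s|)^{-A}(1+|z|)^{a-|\beta|}
\]
for all $i,\beta,j,A$. Let $\Sigma'$ consist of the sums of an element of $\Sigma^{-2}$ and a function $\psi(s,\omega)\cdot z/(1+|z|^2)$, with $\psi$ vector valued and Schwartz in $s$. Recall \eqref{eq:bracket}.

\begin{lemma}[Sphere integrals]\label{lem:sphere}\leavevmode
\begin{enumerate}
\item If $\Phi$ is in $\Sigma^a$ or $\Sigma'$, then $\Gamma[\Phi]=[\Phi_1]$ and $\Gamma[\Phi\,\ell\otimes\ell]=[\Phi_2\,\ell\otimes\ell]$, with $\Phi_1,\Phi_2$ in the same space.
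\item If $\Phi\in\Sigma^a$ and $a\ge0$, then $|[\Phi]|\lesssim\sigma^{-1}(\sigma\tau)^{a/2}\iota^A$.
\item If $\Phi\in\Sigma'$, then $[\Phi]=\OO(\sigma^{-2})$.
\item If $\phi(s,\omega)\in\Sigma^0$, then on $\mathcal R_\pm$,
\begin{align}
[\phi\rho]&=2\pi r^{-2}\phi(\pm r-t,\pm\theta)+\OO(\sigma^{-3}\tau^{-1})\label{eq:exp1}\\
[\p_s\phi]&=\pm2\pi r^{-1}\phi(\pm r-t,\pm\theta)+\OO(\sigma^{-2})\label{eq:exp2}
\end{align}
\end{enumerate}
\end{lemma}
\begin{proof}
1. This is clear for translations, scaling and parameters. For rotations use the invariance of $d\omega$. Let $P_{ij}=\delta_{ij}-\omega_i\omega_j$, and let $\nabla_i$ be the tangential derivative in $\omega$ at fixed $x$. Then
\begin{equation}\label{eq:nabla}
\nabla_is=z_i\qquad\qquad\nabla_iz_j=-z_i\omega_j-(s+t)P_{ij}
\end{equation}
Let $\Gamma$ be the Lie derivative along the boost $t\p_i+y_i\p_t$. We find
\[
(\Gamma+\nabla_i)s=-\omega_is\qquad(\Gamma+\nabla_i)z_j=-z_i\omega_j-sP_{ij}\qquad(\Gamma+\nabla_i)\ell=-\omega_i\ell
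\]
So $\Gamma+\nabla_i$ preserves the classes. For $\Sigma'$ one drops a term with the factor $\omega\cdot z$, which vanishes in \eqref{eq:bracket}. Finally $\int\nabla_i(\cdot)\,d\omega=2\int\omega_i(\cdot)\,d\omega$.

2. We have $|s|\ge|t|-r$ on the sphere, which yields the factor $\iota^A$. So we may work on $\mathcal R_\pm$. Parametrize $\omega$ by $s$ and the angle $\varphi$ about $\theta$. Then $d\omega=r^{-1}ds\,d\varphi$, and $|z|^2=(r-t-s)(r+t+s)\lesssim\sigma\tau(1+|s|)^2$.

3. By the first item it suffices to bound $[\Phi]$ itself. For $\Sigma^{-2}$ use $\int(1+|z|^2)^{-1}d\omega\lesssim r^{-2}\log r$. For the other summand, note that $|\omega\mp\theta|\lesssim|z|/r$ on the hemisphere about $\pm\theta$. Replacing $\psi(s,\omega)$ by $\psi(s,\pm\theta)$ there changes the integrand by $O(r^{-1}(1+|s|)^{-A})$. On a circle of constant $s$, the length $|z|$ is constant and the mean of $z$ is $|z|^2\theta/r$. So the mean of the new integrand obeys the same bound. Now integrate in $s$.

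4. The support of $\rho$ consists of two caps $\omega=\pm(1-|\xi|^2/r^2)^{1/2}\theta+\xi/r$, with $\xi\perp\theta$ and $|\xi|=|z|\le1$. On them
\[
d\omega=r^{-2}(1-|\xi|^2/r^2)^{-1/2}d\xi\qquad\qquad s=\pm(r^2-|\xi|^2)^{1/2}-t
\]
So $[\phi\rho]=\sum_\pm r^{-2}\Psi_\pm(\pm r-t,\theta,1/r)$. Here $\Psi_\pm$ is smooth up to $1/r=0$ and Schwartz in its first argument, and $\Psi_\pm(s,\theta,0)=2\pi\phi(s,\pm\theta)$. The $\Gamma$ preserve functions of the form $r^{-j}\Psi(\pm r-t,\theta,1/r)$. On $\mathcal R_\pm$ the term of the opposite sign decays rapidly in $\sigma$. Expanding in $1/r$ gives \eqref{eq:exp1}.

Let $Y=G'(|z|)z/|z|$, a tangent field on $S^2$. By \eqref{eq:nabla} its divergence is $-(s+t)\rho$. The divergence theorem for $\phi Y$ gives
\[
[\p_s\phi]=t[\phi\rho]+\big[(1-|z|G')\p_s\phi+s\phi\rho-Y\cdot\nabla_\omega\phi\big]
\]
with $\nabla_\omega\phi$ taken at fixed $s$. The last integrand is in $\Sigma'$. So \eqref{eq:exp2} follows from \eqref{eq:exp1}.
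\end{proof}

\section{Completeness of causal geodesics}

\begin{lemma}\label{lem:complete}
If $H$ is admissible on $\R^4$ and $\dv H=0$, then its metric is causally geodesically complete.
\end{lemma}
\begin{proof}
We treat the future; the past is symmetric. Parametrize an inextendible causal geodesic by $t$, so $\sigma\approx t$ for large $t$. Write its momentum covector as $e\,(-1,v)$ with $e>0$. The derivative of $t$ with respect to the affine parameter is comparable to $e$, so it suffices to bound $e$ from above.

Causality gives $|v|^2\le1+O(|H|)$. The function $q=r-t$ satisfies $\dot q=\theta\cdot v-1+O(|H|)$, with a dot for $d/dt$. For a large constant $c$, it follows that $\beta=c|H|-\dot q$ satisfies
\[
|v-\theta|^2+\big|1-|v|^2\big|+|H|\lesssim\beta
\]
Hamilton's equation for $e$, with $g^{\mu\nu}=|\det g|^{-1/2}\gd^{\mu\nu}$, therefore gives
\[
|\dot e/e|\lesssim|L\p_tH|+|\p H|\beta\lesssim t^{-3/2+\delta}+t^{-1+\delta}\tau^{-1/2}(c|H|-\dot q)
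\]
The term with $|H|$ is $O(t^{-2+2\delta})$. The term with $\dot q$ has a bounded integral, by integration by parts, since $\tau^{-1/2}\dot q$ has a primitive of size $O(t^{1/2})$. So $\log e$ is bounded.
\end{proof}

\end{document}
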